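\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}}\nc{\Shv}{\on{Shv}}\nc{\QCoh}{\on{QCoh}}\nc{\Rep}{\on{Rep}}
\nc{\LS}{\on{LS}}\nc{\Dmod}{\on{D-mod}}\nc{\Poinc}{\on{Poinc}}\nc{\MS}{\on{SS}}
\nc{\ev}{\on{ev}}\nc{\End}{\on{End}}\nc{\temp}{\mathrm{temp}}\nc{\dR}{\mathrm{dR}}
\nc{\cG}{{\check G}}\nc{\BC}{\mathbb C}\nc{\BR}{\mathbb R}\nc{\BO}{\mathbb O}
\nc{\BM}{\mathbb M}\nc{\CA}{\mathcal A}\nc{\CC}{\mathcal C}\nc{\CE}{\mathcal E}
\nc{\CO}{\mathcal O}\nc{\CT}{\mathcal T}\nc{\CV}{\mathcal V}\nc{\CW}{\mathcal W}
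\nc{\fB}{\mathfrak B}\nc{\fm}{\mathfrak m}\nc{\ee}{\mathsf e}\nc{\sE}{\mathsf E}
\nc{\sU}{\mathsf U}\nc{\one}{\mathbf 1}\nc{\mmod}{\text{-}\mathrm{mod}}

\begin{document}

\title{Geometric Langlands over the Hitchin base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a smooth connected projective curve over $\BC$, let $G$ be a connected
reductive group with dual group $\cG$, and let
$$h:T^*\Bun_G\to\fB$$
be the Hitchin map. The Betti geometric Langlands equivalence describes the sheaves on
$\Bun_G$ whose microsupport lies in $h^{-1}(0)$.

In this paper we prove a Langlands equivalence for $h^{-1}(a)$, for every $a\in\fB$.
We also show that an equivariant map to the Bruhat--Tits building of $\cG$ is a Hecke
eigenvalue if and only if it is harmonic.

\ssec{What was known before?}

\sssec{}
The de Rham geometric Langlands conjecture was proved in the series that ends with
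\cite{GLC5}. By \cite{GLC1}, it implies the Betti conjecture of \cite{BZN}, whose
tempered form reads
\begin{equation}\label{e:Betti}
\QCoh(\LS^{\mathrm{Betti}}_\cG)\simeq\Shv_{\mathrm{Nilp}}(\Bun_G)_\temp .
\end{equation}
Nilpotent microsupport is exactly the condition under which the Hecke functors are
locally constant along $X$, see \cite{NY,AGKRRV}. Thus the other Hitchin fibers need a
different spectral side.

\sssec{}
Mirror symmetry suggests that all Hitchin fibers carry Hecke eigensheaves
\cite{KW,DP}. Since these fibers are not conic, one has to use Tamarkin's coefficients
\cite{Tam}. Shende \cite{She} attached microsheaves to smooth fibers in the stable
locus, and Kuwagaki--Petr--Shende \cite[Remark 1.8]{KPS} quantized rational ones over
the Novikov ring. Both papers leave the Hecke property open. Mirror symmetry for
particular ramified Hitchin systems is studied in \cite{BBMY,BHOS,JY}.

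\sssec{}
On the spectral side, an equivariant harmonic map to a building, in the sense of
Gromov--Schoen \cite{GS}, determines a point of $\fB$.
Katzarkov--Noll--Pandit--Simpson \cite{KNPS} showed that WKB limits of flat connections
are such maps. Kuwagaki \cite{Ku1} related $\hbar$-connections to sheaves microsupported
on spectral curves.

\ssec{What is proved here?}

\sssec{}
Let $\CT$ be the Tamarkin category over the Novikov field $\Lambda$
(Sect.~\ref{ss:coeff}). For $a\in\fB$, let $\Shv_a(\Bun_G)$ be the category of
$\CT$-valued sheaves on $\Bun_G$ with microsupport in $h^{-1}(a)$.

Let $\CC$ be a symmetric monoidal category over $\CT$. A \emph{$\cG$-local system with
coefficients in $\CC$} is a symmetric monoidal functor
$$\CV:\Rep(\cG)\to\Shv(X)\otimes\CC,\qquad V\mapsto\CV^V.$$
It need not be locally constant, because the unit of $\CT$ is not compact. We say that
$\CV$ has \emph{type $a$} if each $\CV^V$ is microsupported on the spectral curve of
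$(a,V)$, with the correct multiplicities (Sect.~\ref{sss:type}). Let $\LS^a_\cG$ be the
moduli problem of local systems of type $a$. We write $\QCoh(\LS^a_\cG)$ for the
symmetric monoidal category that carries the universal one.

\begin{mainthm}\label{t:A}
For every $a\in\fB$, the category $\Shv_a(\Bun_G)$ is the largest subcategory of
$\Shv(\Bun_G)\otimes\CT$ on which the Hecke action factors through
$\QCoh(\LS^a_\cG)$. The action on the vacuum Poincar\'e sheaf defines an equivalence
$$\QCoh(\LS^a_\cG)\xrightarrow{\ \sim\ }\Shv_a(\Bun_G)_\temp .$$
\end{mainthm}

There is no hypothesis on $G$, on the genus, or on $a$; the spectral curves may be
singular, reducible or non-reduced. For $a=0$ the theorem is \eqref{e:Betti}, tensored
with $\CT$. Both sides are non-zero for every $a$ (Corollary~\ref{c:nonzero}).

\sssec{}
Let $K$ be a complete non-archimedean extension of $\Lambda$, and let $\sigma$ be a
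$\cG(K)$-local system on $X$. Let $u$ be a continuous $\sigma$-equivariant map from the
universal cover of $X$ to the extended building $\cG(K)/\cG(O_K)$. It defines a norm on
each $\sigma^V$. The sheaves of open unit balls $\sigma^{V,+}\subset\sigma^V$ form a
$\cG$-local system with coefficients in $\CT_K$, the Tamarkin category over $K$. So
we can speak of Hecke eigensheaves with eigenvalue $(\sigma,u)$.

Following \cite{GS,KNPS}, we call $u$ \emph{harmonic} if it is Lipschitz and, outside a
finite subset of $X$, it is locally a harmonic map into an apartment. In this case $du$
is the real part of a bounded multivalued holomorphic form, which defines a point
$a(u)\in\fB$.

\begin{mainthm}\label{t:B}
There is a non-zero Hecke eigensheaf with eigenvalue $(\sigma,u)$ if and only if $u$ is
harmonic. In that case the category of tempered eigensheaves is equivalent to $\CT_K$,
and every eigensheaf is microsupported on the Hitchin fiber over $a(u)$.
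\end{mainthm}

For $G=\mathbb G_m$ this is Abel's theorem and its converse: a multivalued function $f$
on $X$ is harmonic if and only if $\sum f(x_i)$ is constant on linear systems.

\ssec{How does the proof go?}

\sssec{}
The de Rham equivalence implies formally that tempered Betti sheaves are modules over
one idempotent algebra $\sE$ in $\Rep(\cG)_{\mathrm{Ran}}$. A local system is therefore
automorphic exactly when it sends $\sE$ to the unit. The main point is to prove this for
every local system microsupported on a spectral curve. There are two steps.

\sssec{}
First, we show that such a local system splits on the Stokes sectors of the spectral
curve, after a conservative change of coefficients. It is then described by finitely
many gluing matrices. This reduces us to a harmonic norm over a field.

\sssec{}
Second, we prove a converse to \cite{KNPS}: every harmonic norm comes from an algebraic
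connection over the ring $\BO$ of numbers of size $e^{o(1/\hbar)}$. The algebra $\sE$
is sent to the unit at every point of the de Rham moduli stack. Integrality over $\BO$
carries this back to the Betti side. As in \cite{GLC5}, it is the algebraic structure
of the de Rham moduli stack that makes the argument work.

\ssec{What is left open?}

The proof uses the theorem of \cite{GLC5} and does not reprove it. We describe only the
tempered part of $\Shv_a(\Bun_G)$. We treat $\LS^a_\cG$ as a functor of points, and do
not prove that it is a formal algebraic stack. We do not glue the equivalences as $a$
varies. Finally, the method needs residue characteristic zero, so it says nothing about
$p$-adic buildings.

\ssec{Contents}

Sect.~\ref{s:recall} collects the results that we quote. Sect.~\ref{s:reduce}
introduces $\sE$. In Sect.~\ref{s:main} we state three auxiliary results and deduce
Theorems \ref{t:A} and \ref{t:B} from them. These results are proved in
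Sects.~\ref{s:Hecke}, \ref{s:split} and \ref{s:alg}.

\sssec{Conventions}
Categories are presentable and stable, and functors are derived. We fix a square root
of the canonical bundle and use it to remove the half-twist on $\Bun_G$. We identify
holomorphic covectors with their real parts.

\section{Recollections}\label{s:recall}

\ssec{Coefficients}\label{ss:coeff}

\sssec{}
Let $\Lambda$ be the field of series $\sum c_iT^{r_i}$, where $c_i\in\BC$ and the real
numbers $r_i$ tend to $+\infty$. We put $\|T\|=e^{-1}$. For a complete extension $K$ of
$\Lambda$, let $\fm_K\subset O_K$ be the maximal ideal of its valuation ring.

Let $\CT_K$ be the category of complexes of $O_K$-modules whose tensor products with
$K$ and with $O_K/\fm_K$ vanish. It is symmetric monoidal, with unit
$\one=(K/\fm_K)[-1]$. We regard any complex of $O_K$-modules as an object of $\CT_K$ by
tensoring it with $\one$. We write $\CT=\CT_\Lambda$ and $O=O_\Lambda$. See
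\cite{Ku2,Sch1} for the relation to Tamarkin's original definition.

A \emph{coefficient category} is a symmetric monoidal category $\CC$ with a symmetric
monoidal functor $\CT\to\CC$. We write $\Shv(Y,\CC)=\Shv(Y)\otimes\CC$, where $\Shv(Y)$
is the category of all sheaves of $\BC$-vector spaces.

\begin{lem}\label{l:domain}
The tensor product of two non-zero objects of $\CT_K$ is non-zero.
\end{lem}

\begin{proof}
Over a valuation ring the K\"unneth formula holds and $\on{Tor}_1$ is left exact. A
non-zero cohomology module of an object of $\CT_K$ is torsion and is not killed by
$\fm_K$. Hence it contains some $O_K/I$ with $0\ne I\subset T^\epsilon O_K$ and
$\epsilon>0$. For two such ideals, $\on{Tor}_1(O_K/I,O_K/J)=(I\cap J)/IJ$ is non-zero.
\end{proof}

\ssec{Microsupport}

\sssec{}
For a continuous function $g:Y\to\BR$, let $\ee^g$ be the subsheaf
$\{c:\|c\|e^{g}<1\}$ of the constant sheaf $\Lambda$. In $\Shv(Y,\CT)$ we have
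$\ee^0=\one$ and $\ee^g\otimes\ee^{g'}=\ee^{g+g'}$.

Let $Y$ be a manifold and $F\in\Shv(Y,\CT)$. The microsupport $\MS(F)\subset T^*Y$
consists of the $(y,\xi)$ such that $(y,0;\xi,1)$ lies in the usual microsupport of
$F\boxtimes\ee^t$ on $Y\times\BR_t$. For instance, $\MS(\ee^g)$ is the graph of $dg$
when $g$ is smooth. On a smooth stack we use smooth charts. The results of \cite{KS}
hold for unbounded complexes, see \cite[Sect.~3]{Zh}.

\sssec{}
A \emph{lens} is an object $L=\ee^{-g_1}/\ee^{-g_0}$, where $g_0\le g_1$ are smooth
functions that agree outside a compact set. Its \emph{shadow} is the union of the
segments $[dg_0(y),dg_1(y)]$ over the support of $g_1-g_0$. We will use three standard
facts.

\begin{itemize}
\item[(M1)] An open set $\Omega\subset T^*Y$ misses $\MS(F)$ if and only if
$\Gamma(Y,F\otimes L)=0$ for all lenses with shadow in $\Omega$
(\cite[Sect.~3]{GV}, \cite[Sect.~3]{Zh}).
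\item[(M2)] On an interval, $\MS(F)\subset\{\xi\le0\}$ if and only if
$\Gamma([s,t],F)\to F_s$ is an isomorphism for all $s<t$ (\cite[Sect.~5.2]{KS}). In this
case we obtain \emph{transport} maps $F_s\to F_t$.
\item[(M3)] If $\MS(F)$ is empty, then $F=0$ (\cite{Tam}).
\end{itemize}

For $F\in\Shv(Y,\CC)$ we take (M1) as the definition of microsupport. Lenses are
dualizable and compactly supported. Hence the duals of the lenses with shadow outside a
closed set $\Sigma$ generate one term of a continuous $\CT$-linear semi-orthogonal
decomposition of $\Shv(Y,\CT)$. It follows that
$\Shv_\Sigma(Y,\CC)=\Shv_\Sigma(Y,\CT)\otimes_\CT\CC$. So (M2), (M3) and the estimate
for inverse images hold with coefficients in $\CC$.

\sssec{}
Locally on a ramified cover of $X$, a point $a\in\fB$ is represented by a holomorphic
$1$-form $\theta$ with values in $\mathfrak t^*=\check{\mathfrak t}$. For a
finite-dimensional $V\in\Rep(\cG)$, the \emph{branches} of $(a,V)$ are the forms
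$\on{Re}\langle\mu,\theta\rangle$, where $\mu$ runs over the weights of $V$ with
multiplicities. The \emph{spectral curve} $\Sigma_{a,V}\subset T^*X$ is the union of
their graphs. The branches of all $V$ over one disc determine $a$.

\ssec{The Hecke action}

\sssec{}
Besides $\Shv$ and $\Dmod$, we use the theory $\Shv^c$ of ind-constructible sheaves. It
maps to $\Shv$, and it embeds in $\Dmod$ as the ind-regular holonomic objects. Set
$$\CA=\Rep(\cG)_{\mathrm{Ran}}
=\underset{I\to J}{\on{colim}}\ \Rep(\cG)^{\otimes I}\otimes\Shv(X^J),$$
the colimit being over the twisted arrows category of finite sets
\cite[Sect.~11]{AGKRRV}. Define $\CA^c$ and $\CA^\dR$ in the same way. These symmetric
monoidal categories act compatibly on the corresponding categories of sheaves on
$\Bun_G$. The object given by $V$ and $\mathcal F\in\Shv(X)$ acts by
$F\mapsto\on{pr}_*(H_V(F)\otimes\mathcal F)$, where
$H_V(F)\in\Shv(\Bun_G\times X)$ is the Hecke transform.

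\sssec{}
The category $\CA$ has a universal property: a local system $\CV$ with coefficients in
$\CC$ is the same as a symmetric monoidal functor
$$\ev_\CV:\CA\to\CC,\qquad (W,\mathcal F)\mapsto\Gamma(X^J,\mathcal F\otimes\CV^W).$$
The category $\CA^\dR$ has the analogous property. Hecke eigensheaves with eigenvalue
$\CV$ are the $(\CA\otimes\CC)$-linear functors $\CC\to\Shv(\Bun_G,\CC)$.

\ssec{The de Rham equivalence}

Let $\LS_\cG$ be the stack of de Rham local systems, and let $\Poinc$ be the vacuum
Poincar\'e sheaf. We need the following results.

\begin{itemize}
\item[(L1)] The functor $\on{Loc}:\CA^\dR\to\QCoh(\LS_\cG)$ has a continuous,
$\CA^\dR$-linear, fully faithful right adjoint, and the Hecke action factors through
$\on{Loc}$ (\cite[Sect.~1.2]{GLC1}, \cite[Proposition 1.1.4]{GLC4}).
\item[(L2)] The object $\Poinc$ is compact and regular holonomic. The action on it
defines an equivalence $\QCoh(\LS_\cG)\simeq\Dmod(\Bun_G)_\temp$ (\cite{GLC1,GLC5}).
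\item[(L3)] The right adjoint to the inclusion of $\Dmod(\Bun_G)_\temp$ is the action
of an object $\one_\temp$ of the spherical Hecke category at a point of $X$
(\cite{Ber}).
\end{itemize}

The spherical category also acts on Betti sheaves. We define tempered Betti sheaves as
the image of $\one_\temp$.

\section{Reduction to a question about local systems}\label{s:reduce}

The material of this section is formal, and we claim no novelty for it; compare
\cite{AGKRRV} and \cite{Sch2}.

\ssec{The idempotent}

By (L1), $\QCoh(\LS_\cG)$ is the category of modules over an idempotent algebra
$\sE\in\CA^\dR$. Let $\sU$ be the fiber of the unit map of $\sE$.

\begin{prop}\label{p:E}
The algebra $\sE$ belongs to $\CA^c$. The action on $\Poinc$ defines an equivalence
$$\sE\mmod(\CA)\simeq\Shv(\Bun_G)_\temp .$$
\end{prop}

\sssec{Proof of Proposition \ref{p:E}}
For a smooth stack $Z$, define $\CA^c(Z)$ by replacing $X^J$ with $X^J\times Z$. It is
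a full subcategory of $\CA^\dR\otimes\Dmod(Z)$. Membership in it can be tested on the
components of an object, i.e., by applying the right adjoints of the tautological
functors to the colimit.

Put $\mathbf P(N)=N\star\Poinc$. The components of the right adjoint $\mathbf P^R$ are
the functors $\on{Hom}(\Poinc,H_{W^*}(-))$. They preserve ind-regular holonomicity,
since $\Poinc$ is compact and regular holonomic. By (L1)--(L3),
$$\mathbf P^R\mathbf P\simeq\sE\otimes-,\qquad
\mathbf P\mathbf P^R\simeq\one_\temp\star-.$$
Hence $\sE\in\CA^c$, and for every $Z$ we have an equivalence
\begin{equation}\label{e:Z}
\mathbf P:\sE\mmod(\CA^c(Z))\simeq\Shv^c(\Bun_G\times Z)_\temp .
\end{equation}

The Hecke correspondences are ind-proper and are locally products. So $\mathbf P$,
$\sE\otimes-$ and $\one_\temp\star-$ commute with $*$-pullback, tensor product and
$!$-pushforward in the variable $Z$. They also commute with the passage from $\Shv^c$
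to $\Shv$.

Take $Z=\Bun_G$, and let $\mathbf Q$ correspond under \eqref{e:Z} to
$\one_\temp\star\Delta_!\BC$. Viewed as a kernel, it defines a functor
$\mathbf Q:\Shv(\Bun_G)\to\sE\mmod(\CA)$ with
$\mathbf P\mathbf Q\simeq\one_\temp\star-$. For every $Z$, composition with the kernel
$\mathbf Q$ is then inverse to \eqref{e:Z}. Thus
$\mathbf Q\circ\mathbf P(N)\simeq\sE\otimes N$ for $N\in\CA^c(Z)$, naturally in $N$ and
$Z$.

Apply this to $Z=X^J$ and to the kernels of the tautological functors
$\Shv(X^J)\to\CA$. Passing to the colimit, we obtain
$\mathbf Q\mathbf P\simeq\sE\otimes-$ on $\CA$.
\qed[Proposition \ref{p:E}]

\ssec{Changing the group}

\sssec{}
Let $H\subset H'$ be reductive groups. Since $H'/H$ is affine, a reduction of an
$H'$-local system $\CV$ to $H$ is a map of commutative algebras from $\CV^{\CO(H'/H)}$
to the unit. In both the Betti and the de Rham settings, pullback along
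$X\to\mathrm{pt}$ has a $\CC$-linear left adjoint. So the induced functor on
commutative algebras has a left adjoint that commutes with change of $\CC$, namely
factorization homology. We conclude that $\CA_H$ is the category of modules over a
commutative algebra in $\CA_{H'}$. In the de Rham setting, $\LS_H$ is the relative
spectrum of the image of this algebra on $\LS_{H'}$.

\sssec{}\label{sss:GLn}
For an embedding $\cG\subset GL_n$, this gives
$\QCoh(\LS_\cG)\simeq\CA^\dR_\cG\otimes_{\CA^\dR_{GL_n}}\QCoh(\LS_{GL_n})$. Hence the
object $\sU$ for $\cG$ is the image of the object $\sU$ for $GL_n$. So the vanishing of
$\ev_\CV(\sU)$ can be checked on the induced $GL_n$-local system.

\sssec{}\label{sss:eigen}
For the diagonal $\cG\subset\cG\times\cG$, we find that $\ev_\CV$ identifies $\CC$ with
modules over an algebra in $\CA\otimes\CC$; this is Beilinson's projector. Hence the
category of eigensheaves is $\Shv(\Bun_G)\otimes_\CA\CC$, and its forgetful functor is
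conservative. By Proposition~\ref{p:E}, its tempered part is
$$\ev_\CV(\sE)\mmod(\CC).$$

\section{The main argument}\label{s:main}

\ssec{Local systems of a given type}

\sssec{}\label{sss:type}
A local system $\CV$ has \emph{type $a$} if the following holds for every $V$.
\begin{itemize}
\item[(i)] $\MS(\CV^V)\subset\Sigma_{a,V}$.
\item[(ii)] Suppose that, after a change of coefficients $\CC\to\CC'\neq0$, the object
$\CV^V$ is isomorphic over some disc to $\bigoplus_j\ee^{f_j}$, where the $df_j$ are
branches of $(a,V)$. Then each branch occurs with its multiplicity.
\end{itemize}

A local system \emph{of rank $n$} is a $GL_n$-local system. We identify it with its
value on the standard representation. An isomorphism between these values extends to
the functors, because $\CO(GL_n)$ is a polynomial algebra localized at the determinant.

\sssec{}
A \emph{cover} of $\CC$ is a family of commutative algebras $B_\alpha\in\CC$ such that
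$\one$ lies in the localizing tensor ideal that they generate. A property holds
\emph{locally on $\CC$} if it holds in each $B_\alpha\mmod(\CC)$ for some cover. Covers
can be composed, and an object that is locally zero is zero. Locally on $\CC$, we can
do each of the following.
\begin{itemize}
\item[(C1)] Base change along $O\to O/T^\eta$, for any $\eta>0$.
\item[(C2)] Make a given stalk of a local system of rank $n$ free. Indeed, the unit is
a direct summand of $\CO(GL_n)$.
\item[(C3)] Make finitely many elements of $\pi_0\End(\one)$ come from a field
$\kappa\supset\BC$ that maps to $\End(\one)$. Indeed, the residue fields of a polynomial
ring generate its derived category \cite{Nee}. In particular, a retract of a finite
free object is locally free.
\item[(C4)] Kill finitely many elements of $\pi_{\pm1}\End(\one)$. Indeed, the free
algebra on an odd generator is an extension of two shifts of $\BC$.
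\end{itemize}

\ssec{Three auxiliary results}

\sssec{}
The first one will be proved in Sect.~\ref{s:Hecke}.

\begin{prop}\label{p:Hecke}
Let $F\in\Shv(\Bun_G,\CT_K)$, and let $V$ be a representation of dimension $n$.

\noindent{\em(a)} If $(\theta,\xi)\in\MS(H_V(F))\subset T^*\Bun_G\times T^*X$, then
$\xi\in\Sigma_{h(\theta),V}$ and $h(\theta)\in h(\MS(F))$.

\noindent{\em(b)} Let $f_1,\dots,f_n$ be smooth functions on a disc $D\subset X$, and
put $f_J=\sum_{j\in J}f_j$. Suppose that
$H_{\wedge^kV}(F)\simeq\bigoplus_{|J|=k}F\boxtimes\ee^{f_J}$ over $D$, for all $k$. Then
for every $\theta\in\MS(F)$, at every point of $D$, the $df_j$ are the branches of
$(h(\theta),V)$ with their multiplicities.
\end{prop}

Point (a) and the estimate for proper direct images give, for a lens $L$ on $X$:
\begin{equation}\label{e:lens}
\text{if the shadow of $L$ misses $\Sigma_{h(\theta),V}$, then }
\theta\notin\MS\big(\on{pr}_*(H_V(F)\otimes L)\big).
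\end{equation}
Using lenses on $\Bun_G$ instead, we see that the action of $\CA$ preserves the
condition $\MS(F)\subset h^{-1}(B)$, for any closed $B\subset\fB$.

\sssec{}
The second result will be proved in Sect.~\ref{s:split}.

\begin{prop}\label{p:split}
Let $\Sigma=\Sigma_{a,V}$.

\noindent{\em(a)} The curve $X$ is covered by finitely many closed subanalytic discs
$S$, on each of which the branches have continuous subanalytic primitives $f_i$, with
the following property. If $\CV$ is a local system of rank $n$ with coefficients in
$\CC$ and $\MS(\CV)\subset\Sigma$, then, locally on $\CC$, the object $\CV|_S$ is a
finite direct sum of objects $\ee^{f_i}$.

\noindent{\em(b)} Let $x$ be a point over which distinct branches do not meet. Let
$(\sigma,u)$ be a continuously normed $K$-local system of rank $n$ near $x$, with
$\MS(\sigma^+)\subset\Sigma$. Then near $x$ there is a flat orthogonal basis $v_j$ such
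that each $d\log\|v_j\|$ is a branch. Moreover, there are points $P,Q$ at which this
basis is orthogonal, such that any automorphism of $\sigma$ fixing $u(P)$ and $u(Q)$
fixes $u(y)$ for all $y$ near $x$.
\end{prop}

\sssec{}
Let $Z\subset X$ be finite, let $\sigma$ be a $K$-local system of rank $n$ on $X-Z$
with a norm $u$, and let $\epsilon>0$. We say that $(\sigma,u)$ is \emph{harmonic modulo
$T^\epsilon$} if:
\begin{itemize}
\item[(N1)] Locally on $X-Z$ there is a flat orthogonal basis $v_j$ for which the
functions $\log\|v_j\|$ are harmonic. Their gradients are bounded uniformly on $X-Z$.
\item[(N2)] As $x\to p\in Z$, the norms $u(x)$ on the multivalued flat sections converge
to a norm $u(p)$ that has an orthonormal basis. For this norm the local monodromy
satisfies $\|M_p-1\|<e^{-\epsilon}$.
\end{itemize}
Then $\sigma^+/T^\epsilon$ extends to a local system $\CV_0$ of rank $n$ on all of $X$,
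with coefficients in $O_K/T^\epsilon$-modules in $\CT_K$. Its stalk at $p$ is the open
unit ball of $u(p)$ modulo $T^\epsilon$. The third result will be proved in
Sect.~\ref{s:alg}.

\begin{thm}\label{t:harm}
In this situation $\ev_{\CV_0}(\sU)=0$.
\end{thm}

\ssec{Proof of Theorem \ref{t:A}}

\sssec{Step 1}
We first construct $\QCoh(\LS^a_\cG)$. Let $\CV$ be the universal local system over
$\CA\otimes\CT$. Condition (i) is the vanishing of the objects
$\Gamma(X,\CV^V\otimes L)$, where $L$ is a lens with shadow outside $\Sigma_{a,V}$. These
objects are dualizable, by Poincar\'e duality.

Let $D$ be a small disc in the interior of one of the sets $S$, over which distinct
branches do not meet. Let $df_i$ be a branch over $D$, of multiplicity $d$. Let $L_i$ be
the lens obtained by lowering $f_i+|z|^2$ by a small radial bump at the center. Then
$\Gamma(X,\ee^{f_j}\otimes L_i)$ is $\one/T^\eta$ if $df_j=df_i$, and is zero
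otherwise. The Schur functor $\mathbb S$ of the square partition of side $d+1$ kills a
super vector space of dimension $(d'|d')$ if and only if $d'\le d$. So, if (i) holds,
Proposition~\ref{p:split}(a) shows that (ii) is the vanishing of all the objects
$\mathbb S(\Gamma(X,\CV^V\otimes L_i))$.

Thus having type $a$ means killing a certain set $\mathcal N_a$ of dualizable objects.
A dualizable object $N$ is killed universally by the idempotent algebra
$\on{colim}_k\on{cone}(N\otimes N^\vee\to\one)^{\otimes k}$. Hence $\QCoh(\LS^a_\cG)$
exists, and it is the full subcategory of $\CA\otimes\CT$ annihilated by
$\mathcal N_a$.

\sssec{Step 2}
We show that $F$ is annihilated by $\mathcal N_a$ if and only if
$\MS(F)\subset h^{-1}(a)$.

Either condition implies that $F$ is annihilated by the objects that come from (i); for
the second condition, use \eqref{e:lens} and (M3). So we may assume that the action on
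$F$ factors through the quotient $\CC_0$ of $\CA\otimes\CT$ by these objects.

Fix $V$ and $D$. Choose a cover $B_\alpha$ of $\CC_0$ over which $\CV^V|_D$ splits, and
put $F_\alpha=B_\alpha\star F$. The object $F$ and the family $F_\alpha$ generate the
same module subcategory. Hence $h(\MS(F))$ and $\bigcup_\alpha h(\MS(F_\alpha))$ have
the same closure.

The Schur objects attached to $(V,D)$ annihilate $F$ if and only if the multiplicities
in the splitting over $B_\alpha$ are correct whenever $F_\alpha\ne0$. By
Proposition~\ref{p:Hecke}(b) and (M3), this holds if and only if $(h(\theta),V)$ and
$(a,V)$ have the same branches over $D$, with multiplicities, for all $\theta\in\MS(F)$.
Letting $V$ and $D$ vary proves the claim, and with it the first assertion of the
theorem.

\sssec{Step 3}
Let $\CV$ be a local system of type $a$ with coefficients in $\CC$. We show that
$\ev_\CV(\sU)=0$. By Sect.~\ref{sss:GLn}, we may assume that $\CV$ is a local system of
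rank $n$ microsupported on a spectral curve $\Sigma$. The question is local on $\CC$,
and we may discard the members of a cover that are zero.

By Proposition~\ref{p:split}(a), we may assume that $\CV$ is a sum of objects $\ee^{f_j}$
on each closed $2$-cell of a subanalytic cell decomposition of $X$. Subdivide the edges
so that on each of them all the differences $f'_i-f_j$, formed from the two adjacent
cells, are monotone. If $g$ is monotone on an edge, the sections of $\ee^g$ over that
edge are $T^{\max g}\cdot\one$. So the gluing isomorphism along an edge, and its
inverse, are matrices with entries $x_{ij}T^{c_{ij}}$, where
$x_{ij}\in\pi_0\End(\one)$. By descent for closed covers, $\CV$ is determined by these
isomorphisms and by a homotopy, at each vertex, between their cyclic product and the
identity.

By (C3), we may assume that all the $x_{ij}$ lie in a field $\kappa$. Write down the
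equations saying that the matrices are mutually inverse and that the cyclic products
are the identity. Each one is a finite sum $\sum y_rT^r$, with $y_r\in\kappa$ and
$r\ge0$, that vanishes in $\pi_0\End(\one)$. Since $\CC\neq0$, its constant term is
zero. So all the equations hold in $\kappa\otimes O/T^{2\epsilon}$, for some
$\epsilon>0$.

Let $K$ be the Novikov field over $\kappa$. Read over $K$, the same matrices are
isometries. They define a normed local system $(\sigma,u)$ on the complement of the
vertices, which satisfies (N2). Let $\CV_0$ be the extension of $\sigma^+/T^\epsilon$ to
$X$. By (C1), we may assume that $\CC$ is linear over
$\kappa\otimes O/T^\epsilon=O_K/T^\epsilon$. Now $\CV$ and the base change of $\CV_0$
differ only in the homotopies at the vertices, i.e., by finitely many elements of
$\pi_1\End(\one)$. By (C4), we may assume that $\CV$ is the base change of $\CV_0$.

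Let $L$ be a lens supported away from the vertices, with shadow outside $\Sigma$. The
object $N=\Gamma(X,\sigma^+\otimes L)\in\CT_K$ is dualizable and vanishes in $\CC$. So
its tensor product with the non-zero object $\underline{\End}(\one_\CC)\in\CT_K$ is
zero. By Lemma~\ref{l:domain}, $N=0$. Thus $\MS(\sigma^+)\subset\Sigma$.

Let $Z$ consist of the vertices and of the points over which distinct branches meet.
Proposition~\ref{p:split}(b) shows that (N1) holds on $X-Z$. So Theorem~\ref{t:harm}
gives $\ev_{\CV_0}(\sU)=0$, and hence $\ev_\CV(\sU)=0$.

\sssec{Step 4}
By Step 3, applied to the universal local system of type $a$, the subcategory
$\QCoh(\LS^a_\cG)\subset\CA\otimes\CT$ consists of $\sE$-modules. Tensor the equivalence
of Proposition~\ref{p:E} with $\CT$, and pass to the objects annihilated by
$\mathcal N_a$ on both sides. By Steps 1 and 2, the result is the required equivalence.
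\qed[Theorem \ref{t:A}]

\ssec{Proof of Theorem \ref{t:B}}

\sssec{}
Suppose that $u$ is harmonic. In a faithful representation, $(\sigma,u)$ is harmonic
modulo any $T^\epsilon$. By Theorem~\ref{t:harm}, Sect.~\ref{sss:GLn} and (C1), we have
$\ev_{\sigma^+}(\sE)=\one$. By Sect.~\ref{sss:eigen}, the category of tempered
eigensheaves is $\CT_K$.

For the assertion about microsupport, apply Proposition~\ref{p:Hecke}(b), for all $V$,
to a disc that $u$ maps into an apartment.

\sssec{}
Conversely, let $F\ne0$ be an eigensheaf. Choose $\theta\in\MS(F)$ and a faithful $V$,
and put $\Sigma=\Sigma_{h(\theta),V}$. Let $L$ be a lens with shadow outside $\Sigma$,
and put $N=\Gamma(X,\sigma^{V,+}\otimes L)$. By \eqref{e:lens}, we have
$\theta\notin\MS(F\otimes N)$. If $N$ were non-zero, (M1) and Lemma~\ref{l:domain} would
give $\MS(F\otimes N)=\MS(F)$. Hence $N=0$, and so $\MS(\sigma^{V,+})\subset\Sigma$.

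Now Proposition~\ref{p:split}(b) applies at all but finitely many $x$. Choose an
apartment of $\cG$ that contains $u(P)$ and $u(Q)$, and let $\check T$ be its torus.
Then $\check T(O_K)$ fixes $u(y)$ for $y$ near $x$. The fixed set of $\check T(O_K)$ is
the apartment, so $u(y)$ lies in it. A suitably ordered and scaled weight basis of $V$
differs from the basis $v_j$ by an automorphism that fixes $u(P)$ and $u(Q)$. So the
weights of $V$, evaluated on $u$, are primitives of branches. Thus $u$ is harmonic near
$x$, with a uniformly bounded gradient. Being continuous, it is Lipschitz everywhere.
\qed[Theorem \ref{t:B}]

\ssec{Non-vanishing}

\begin{cor}\label{c:nonzero}
Every Hitchin fiber contains the microsupport of a non-zero tempered Hecke eigensheaf.
\end{cor}

\begin{proof}
Choose a family of $\hbar$-opers \cite{BD} whose Higgs field at $\hbar=0$ is minus a
Higgs field over $a$. Take $\hbar$ infinitesimal, as in Sect.~\ref{ss:Rob}. As in
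\cite{KNPS}, the monodromy and the fibers of the bundle define a local system $\sigma$
over the Robinson field and a Lipschitz map $u$.

Consider a path along which distinct branches have distinct values on the tangent
vector. The classical estimate for slowly varying systems \cite[Lecture 6]{Cop} says
that parallel transport along it, in any representation, has norm $e^{\Delta f}$, where
$df$ is the largest branch. Applied to exterior powers, this gives all the singular
values of the transport. So the argument of Sect.~\ref{ss:field} splits $\sigma^V$ into
lines, one for each branch. As above, $u$ is harmonic and $a(u)=a$. Now apply
Theorem~\ref{t:B}.
\end{proof}

\section{Hecke functors and microsupport}\label{s:Hecke}

In this section we prove Proposition~\ref{p:Hecke}. The geometry is the one used for
the nilpotent cone in \cite{NY} and \cite[Sect.~20]{AGKRRV}.

\ssec{The upper bound}

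\sssec{}
The assertions are local. After adding a deep level structure at an auxiliary point,
we may treat $\Bun_G$ as a manifold. Write $H_V(F)=q_*(p^*F\otimes\mathrm{Sat}_V)$,
where $p$ and $q$ map the Hecke stack to $\Bun_G$ and to $\Bun_G\times X$. The support
of $\mathrm{Sat}_V$ is proper over $\Bun_G\times X$. It is a union of smooth strata
$\mathcal H^\mu$, where $\mu$ is a weight of $V$.

Let $z$ be a coordinate at $x$, and trivialize the bundles near $x$ so that a given
point of $\mathcal H^\mu$ is the modification $z^\mu$. The residue computation of
\emph{loc.~cit.} says that $q^*(\theta',\xi)=p^*\theta$ on the tangent space to
$\mathcal H^\mu$ if and only if
\begin{equation}\label{e:res}
\theta=\theta'\text{ on }X-x\qquad\text{and}\qquad
\xi=\on{Re}\langle\mu,\theta(x)\rangle .
\end{equation}
(We choose the sign of the identification $\mathfrak t^*=\check{\mathfrak t}$ so that
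this holds.) Here $\theta(x)$ lies in the parabolic subalgebra defined by $\mu$. Hence
$\xi\in\Sigma_{h(\theta),V}$.

\sssec{}
Locally, $p^*F\otimes\mathrm{Sat}_V$ is the external product of $F$, the constant sheaf
on $X$, and a sheaf constructible with respect to the Schubert cells. So every covector
in its microsupport restricts on the stratum to $p^*\theta$, for some $\theta\in\MS(F)$.
The estimate for proper direct images and \eqref{e:res} now give
Proposition~\ref{p:Hecke}(a).

\ssec{The lower bound}

\begin{lem}\label{l:lower}
Let $\theta\in\MS(F)$, and let $\theta_s\in\check{\mathfrak t}\otimes T^*_xX$ represent
the semisimple part of $\theta(x)$. Let $\lambda$ be an extremal weight of an irreducible
$V$, and suppose that no other weight of $V$ takes the same value on $\theta_s$. Then
$\xi=\on{Re}\langle\lambda,\theta_s\rangle$ lies in the projection of $\MS(H_V(F))$ to
$T^*X$.
\end{lem}

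\begin{proof}
Identify $\mathfrak g^*$ with $\mathfrak g$, and let $M$ be the centralizer of
$\theta_s$, with Lie algebra $\mathfrak l$. On the formal disc at $x$ we may assume
that $\theta$ takes values in $\mathfrak l$. Then $\on{ad}\theta$ is invertible on
$(\mathfrak g/\mathfrak l)[[z]]$. The coweight $\lambda$ is fixed by the Weyl group of
$M$, so it is central in $M$. Thus the modification $z^\lambda$ takes $\theta$ to a
regular Higgs field $\theta'$.

By the Iwasawa decomposition and the invertibility of $\on{ad}\theta$, every
modification at $x$ under which $\theta'$ remains regular is an $M$-modification. If it
has type $\mu$ for $M$, then the covector on $X$ in \eqref{e:res} is
$\on{Re}\langle\mu,\theta_s\rangle$. By hypothesis, this equals $\xi$ only for
$\mu=\lambda$. So exactly one point of the Hecke correspondence contributes to
$(\theta',\xi)$. It lies in the open stratum, where $\mathrm{Sat}_V$ is a shifted
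constant sheaf.

The tangent space to the Schubert cell at this point is a quotient of
$(\mathfrak g/\mathfrak l)[[z]]$, on which $\on{ad}\theta$ is invertible. Hence the
modification has no infinitesimal deformation under which $\theta$ remains regular. The
same holds for $\theta'$. This means that, near our point, the conormal bundle to
$\mathcal H^\lambda$ in $(\Bun_G\times X)^2$ is the graph of a symplectomorphism. It
takes $(\theta,0)$ to $(\theta',\xi)$.

By \cite[Sect.~7.1]{KS}, the microlocalization of $H_V(F)$ at $(\theta',\xi)$ is
obtained from that of $F\boxtimes\BC_X$ at $(\theta,0)$ by applying the germ of this
kernel. By \cite[Theorem 7.2.1]{KS}, this operation is an equivalence. Therefore
$(\theta',\xi)\in\MS(H_V(F))$.
\end{proof}

\sssec{Proof of Proposition \ref{p:Hecke}(b)}
Fix $x\in D$ and a generic tangent vector at $x$. Let $A(k)$ be the sum of the $k$
largest values of the $df_j$ on it. Define $A'(k)$ in the same way from the branches of
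$(h(\theta),V)$.

We have $(\theta,df_J)\in\MS(H_{\wedge^kV}(F))$, so point (a) gives $A\le A'$. Let $k$ be
a vertex of the concave polygon $A'$. Then $A'(k)$ is attained by a single weight of
$\wedge^kV$, which is extremal in an irreducible summand. Lemma~\ref{l:lower} gives
$A'(k)\le A(k)$. Since $A$ is concave, $A=A'$. As the tangent vector was generic, the
two multisets of covectors coincide.
\qed[Proposition \ref{p:Hecke}]

\section{Splitting on Stokes sectors}\label{s:split}

In this section we prove Proposition~\ref{p:split}, by removing one branch at a time.

\ssec{The top branch on an interval}

\sssec{}
Let $\CW$ be a $\CC$-valued sheaf on an open interval, with
$\MS(\CW)\subset\{\xi=0\}\cup\{\xi\le-\nu(t)\}$ for a positive smooth function $\nu$.
Let $g$ be a smooth function on $[b,c]$ that decreases from $0$ to $-\eta$, with
$-\nu<g'<0$. Put
$$M_\eta(b,c)=\Gamma([b,c],\CW\otimes\ee^0/\ee^{-g}).$$
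By (M2), transport modulo $T^\eta$ factors as
$\CW_b/T^\eta\to M_\eta(b,c)\to\CW_c/T^\eta$.

\begin{lem}\label{l:top}
\noindent{\em(a)} For $a<b\le c<d$, the composition
$$M_\eta(a,b)\to\CW_b/T^\eta\to\CW_c/T^\eta\to M_\eta(c,d)$$
is an isomorphism.

\noindent{\em(b)} Suppose that for some $b<c$ the transport $\CW_b\to\CW_c$ vanishes
modulo $T^\eta$ for all small $\eta$. Then $\MS(\CW)$ misses the zero section.
\end{lem}

\begin{proof}
(a) Extend the two functions $g$ by constants, obtaining $g_0\le g_1$. By (M2), the
composition is the map
$$\Gamma([a,d],\CW\otimes\ee^0/\ee^{-g_0})\to\Gamma([a,d],\CW\otimes\ee^0/\ee^{-g_1}).$$
Its fiber is $\Gamma(\CW\otimes\ee^{-g_1}/\ee^{-g_0})$. The slopes of $g_0$ and $g_1$
lie in $(-\nu,0]$. Tilt both functions slightly downwards and round their corners. This
gives a lens with shadow in $\{-\nu<\xi<0\}$, which pairs to zero with $\CW$. The pair
$(g_0,g_1)$ is an increasing limit of such pairs, so the fiber is zero.

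(b) By (a), the objects $M_\eta$ vanish, for small $\eta$, on intervals to the left of
$b$ and to the right of $c$. By (a) again, they vanish on all short intervals.
Subdividing an interval expresses its $M_\eta$ as a successive extension of those of the
pieces. So all the objects $M_\eta$ vanish. Taking $g'=-\nu/2$, we see that
$\CW\otimes\ee^{-g}$ satisfies the criterion (M2). Hence
$\MS(\CW)\subset\{\xi\le-\nu/2\}$.
\end{proof}

\ssec{Splitting on a rectangle}

\begin{lem}\label{l:rect}
Let $R=(0,1)_s\times(0,t_1)_t$ and $0<t_0<t_1$. Let $f_1,\dots,f_m$ be smooth functions
on $R$ that are continuous on its closure, vanish at $t=0$, and satisfy
$\partial_tf_1<\dots<\partial_tf_m$. Let $\CW\in\Shv(R,\CC)$ be microsupported, on each
line $s=\mathrm{const}$, on the graphs of the $\partial_tf_i$. Suppose that for $t>t_0$
both $\CW$ and the $f_i$ are pulled back from the $t$-line, and that the stalks there
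are locally finite free.

Then, locally on $\CC$, the restriction of $\CW$ to $\{t<t_0\}$ is a finite direct sum
of objects $\ee^{f_i}$.
\end{lem}

\begin{proof}
We use induction on $m$. The case $m=0$ is (M3). Twisting by $\ee^{-f_m}$, we may assume
that $f_m=0$.

Choose $t_0<a<b<c<d<e<t_1$ and a small $\eta$. Base change to $O/T^\eta$, keeping the
name $\CW$. The object $M=M_\eta(d,e)$ belongs to the new coefficient category. By
Lemma~\ref{l:top}(a) it is a retract of $\CW_d$, so we may assume that it is free.

Transport along the lines $s=\mathrm{const}$ gives a map from $\CW$ to the constant sheaf
$M$ over $\{t<d\}$. Let $\CW'$ be its fiber. Over $\{b\le t<d\}$ this map has a section,
namely $M\simeq M_\eta(a,b)\to\CW_b$ followed by transport. So $\CW'$ is a direct
summand of $\CW$ there. The transport $\CW_b\to\CW_c$ factors through
$M_\eta(b,c)\simeq M$, so it vanishes on $\CW'$. By Lemma~\ref{l:top}(b), the
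microsupport of $\CW'$ on each line misses the zero section. By induction, with $(b,d)$
in place of $(t_0,t_1)$, we may assume that $\CW'$ is a sum of objects $\ee^{f_i}$,
$i<m$, over $\{t<t_0\}$.

Each of these $f_i$ decreases in $t$ and vanishes at $t=0$. So the sections of
$\ee^{f_i}$ over $\{t<t_0\}$ are $\one$. The class of the extension
$\CW'\to\CW\to M$ is therefore a matrix over $\pi_{-1}\End(\one)$, and (C4) kills it.
\end{proof}

\ssec{Proof of Proposition \ref{p:split}(a)}

\sssec{}
Fix $p\in X$. On a ramified cover of a neighborhood of $p$, the distinct branches have
harmonic primitives $f_i$ that vanish at $p$. In polar coordinates
$f_i-f_j=r^k\phi(r,\vartheta)$, where $k\ge1$, the function $\phi$ is real analytic, and
$\phi(0,-)$ has simple zeros. So the zeros of the differences form finitely many
analytic arcs $\vartheta=\vartheta_l(r)$. Add a few rays to them. For small $r$, these
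arcs cut the neighborhood into thin sectors, each of which embeds in $X$.

Fix a sector, bounded by $\vartheta_-<\vartheta_+$, and write
$\vartheta=(1-s)\vartheta_-(r)+s\vartheta_+(r)$. On this sector $f_i-f_j$ is the product
of $r^k$, a unit, and factors $(1-s)\alpha(r)+s\beta(r)$, where $\alpha$ and $\beta$ are
analytic and have weakly the same sign.

\sssec{}
Choose a smooth function $\chi(r)$ that equals $1$ near $r=0$ and then decreases to
$0$, with $|r\chi'|$ small. Consider the paths
$$s=\tfrac12+(s_0-\tfrac12)\chi(r),\qquad 0<s_0<1.$$
They move towards $s=\frac12$. So whenever the motion in $s$ decreases the modulus of one
of the above factors, that modulus is at least $(|\alpha|+|\beta|)/2$. Along these
paths we therefore have
$$r\frac{d}{dr}\log|f_i-f_j|\ \ge\ k-O(r)-O(|r\chi'|)\ >\ 0.$$
The paths coincide once $\chi=0$. So the pullback of $\CV$ to the rectangle with
coordinates $(s_0,r)$ satisfies the hypotheses of Lemma~\ref{l:rect}; the stalks are
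locally free by (C2).

Thus, locally on $\CC$, the object $\CV$ splits on the part of the open sector where
$\chi=1$. Let $j$ be the inclusion of this open disc in its closure $S$. We have
$j_*\one=\one$, so $j_*j^*$ is the identity on dualizable objects. Hence the splitting
extends to $S$. The sets $S$ attached to $p$ cover a neighborhood of $p$, and $X$ is
compact.
\qed[Proposition \ref{p:split}(a)]

\ssec{Proof of Proposition \ref{p:split}(b)}\label{ss:field}

Choose a family of smooth paths that sweep out a neighborhood of $x$, that share an
initial and a final segment, and along which the primitives of the distinct branches
satisfy $\dot f_1<\dots<\dot f_m$. (Such paths are called noncritical in \cite{KNPS}.) We
use only that $\sigma^+$ is microsupported, on each path, on the graphs of the
$\dot f_i$. We argue by induction on $n+m$, and we may assume that $f_m=0$.

By (M2), the norms of flat sections do not increase along the paths. Choose $P$ inside
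the initial segment and $Q$ inside the final one. If the transport from $P$ to $Q$ has
norm $<1$, then Lemma~\ref{l:top}(b) removes the branch $df_m$ on every path.

Otherwise there are a flat section $v$ and a flat section $w$ of the dual with
$$\|v\|_P=\|v\|_Q=\|w\|_Q=\langle w,v\rangle=1.$$
Between $P$ and $Q$, monotonicity gives $\|v\|=1$ and $\|w\|\le1$. So $\sigma$ is the
orthogonal sum of $Kv$ and $\ker(w)$ there. Apply the induction hypothesis to $\ker(w)$.

At the end we have a basis that is orthogonal along all the paths between two points
$P$ and $Q$. The ratios $\|v_i\|/\|v_j\|$ are monotone along the paths, so their values
at $y$ lie between their values at $P$ and $Q$. This gives the last assertion.
\qed[Proposition \ref{p:split}(b)]

\section{From harmonic norms to algebraic connections}\label{s:alg}

In this section we prove Theorem~\ref{t:harm}.

\ssec{Numbers of subexponential size}\label{ss:Rob}

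\sssec{}
Fix a sufficiently saturated nonstandard extension ${}^*\BC$ and a positive
infinitesimal $\hbar$. For $z\in{}^*\BC$ put
$$\|z\|=\exp\big(\on{st}(\hbar\log|z|)\big)\in[0,\infty].$$
Let $\BO\subset\BM$ be the valuation rings defined by $\|z\|\le1$ and $\|z\|<\infty$.

The residue field of $\BM$ is the Robinson field. It is algebraically closed and
spherically complete, its value group is $\BR$, and its own residue field is as large as
we wish. By Kaplansky's theorem, $K$ embeds in it isometrically over $\BC$. The
embedding lifts to the henselian $\BC$-algebra $\BM$. From now on we regard $K$ as a
subfield of ${}^*\BC$, with $O_K\subset\BO$.

\sssec{}
Let $Y$ be a smooth projective complex variety. To an open $U\subset Y^{\mathrm{an}}$,
attach the internal holomorphic functions on ${}^*U$ that take values in $\BO$ at all
points with standard part in $U$. Let $\CO^\flat$ be the associated sheaf. By Cauchy's
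estimates it is stable under differentiation. For $\mathcal G\in\QCoh(Y_\BO)$ put
$\mathcal G^\flat=\mathcal G\otimes_{\CO_Y\otimes\BO}\CO^\flat$.

\begin{lem}\label{l:GAGA}
The map $\Gamma(Y_\BO,\mathcal G)\to\Gamma(Y^{\mathrm{an}},\mathcal G^\flat)$ is an
isomorphism.
\end{lem}

\begin{proof}
Both sides commute with colimits, so we may assume that $\mathcal G$ is the pullback of a
line bundle $\mathcal L$ on $Y$. For a Fr\'echet space $\mathcal H$, let
$\mathcal H^\flat\subset{}^*\mathcal H$ consist of the vectors on which every standard
continuous seminorm takes a value in $\BO$. By the open mapping theorem and saturation,
$\mathcal H\mapsto\mathcal H^\flat$ is exact. Apply this functor to the \v Cech complex
of $\mathcal L$ for a finite Stein cover. That complex has finite-dimensional cohomology,
so the result has cohomology $H^*(Y,\mathcal L)\otimes\BO$. Now pass to the colimit over
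covers.
\end{proof}

\ssec{Models}

\sssec{}
Let $(\sigma,u)$ be harmonic modulo $T^\epsilon$. We may assume that its monodromy group
spans the algebra of $n\times n$ matrices over $K$. Indeed, cut a small disc in $X-Z$
along $n^2$ disjoint arcs, add their endpoints to $Z$, and reglue by the matrices
$1+T^NE_{ij}$. For large $N$ this preserves (N1), (N2) and $\CV_0$.

\sssec{}
View $\sigma$ as an internal complex local system. For $p\in Z$ put
$R=-\frac1{2\pi i}\log M_p$, so that $\|R\|<e^{-\epsilon}$ for the norm $u(p)$. Let $E$
be the Deligne extension, which is spanned near $p$ by the sections $z^Rv$ with $v$
flat. Logarithmic connections of rank $n$ on $(X,Z)$ whose residues have bounded
eigenvalues form a bounded family. So, by transfer, $E$ is an ordinary algebraic vector
bundle on $X_{{}^*\BC}$, with a logarithmic connection $\nabla$.

Let $y\in X({}^*\BC)=X(\BO)$ have standard part $x\notin Z$. Then
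$E_y=\sigma_x\otimes_K{}^*\BC$ contains the $\BO$-lattice $L_y$ spanned by an orthonormal
basis for $u(x)$. By \emph{almost all $y$} we mean all $y$ whose standard part lies
outside some finite set.

A \emph{model} is a $\nabla$-stable extension of $E$ to a vector bundle $\CE$ on
$X_\BO$. Its fibers define norms $\|\cdot\|_\CE$. Internal holomorphic sections obey the
maximum principle for these norms, because $\CE^\vee$ has finitely many generators over
any affine open subset of $X$.

\begin{prop}\label{p:model}
There is a model with $\CE_y=L_y$ for almost all $y$.
\end{prop}

\ssec{Proof of Theorem \ref{t:harm}}

\sssec{}
Assume Proposition~\ref{p:model} for the moment. Let $p\in X$, and put $R=0$ if
$p\notin Z$. If $\|v\|_p<1$, then $z^Rv$ has norm $<1$ on a small circle around $p$. By
the maximum principle it is a germ of $\CE^\flat$ at $p$. The same holds in every
representation $W$ of $GL_n$. Using the standard representation and its dual, we see that
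$\CE_p$ is the lattice of $u(p)$. So the residues of $\nabla$ are divisible by
$T^\epsilon$.

Therefore $\bar\CE=\CE/T^\epsilon$ is a point of $\LS_{GL_n}$ with values in
$\BO/T^\epsilon$. Away from $p$ we have $z^Rv\equiv v$ modulo $T^\epsilon$. So we obtain
maps from the sheaves $\CV_0^W$ to the horizontal sections of $(\bar\CE^W)^\flat$,
compatible with tensor products. Here we view $\CV_0^W$ as an ordinary sheaf of
$O_K/T^\epsilon$-modules.

\sssec{}
For a right D-module $\mathcal M$ on $X^J$ and an analytic left D-module $\mathcal N$,
put
$$\langle\mathcal M,\mathcal N\rangle
=\Gamma(X^{J,\mathrm{an}},\mathcal M^{\mathrm{an}}\otimes_{\mathcal D}\mathcal N).$$
For the maps $f$ between powers of $X$, the projection formula gives
$\langle f_*\mathcal M,\mathcal N\rangle\simeq\langle\mathcal M,f^*\mathcal N\rangle$.
For $W\in\Rep(GL_n^J)$, external products give maps of ordinary D-modules
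$$\CO^{\mathrm{an}}\otimes_\BC\CV_0^W\longrightarrow(\bar\CE^W)^\flat
\longleftarrow(\bar\CE^W)^{\mathrm{an}}.$$
They commute strictly with the pullback maps along all $f$. By Lemma~\ref{l:GAGA} and the
usual GAGA theorem, the right arrow becomes an isomorphism after pairing with any
$\mathcal M$. For regular holonomic $\mathcal M$, the outer terms compute $\ev_{\CV_0}$
and the fiber of $\on{Loc}$ at $\bar\CE$. We obtain a natural transformation of functors
on $\CA^c$,
$$\ev_{\CV_0}\longrightarrow\on{Loc}(-)|_{\bar\CE}.$$

Apply it to the unit map of $\sE$, which $\on{Loc}$ inverts. We find that the non-zero
map $\fm_K/T^\epsilon\fm_K\to\BO/T^\epsilon$ factors through $\ev_{\CV_0}(\sE)$. Hence
$\ev_{\CV_0}(\sE)\ne0$.

Since $\sE\otimes\sU=0$, the tensor product of $\ev_{\CV_0}(\sE)$ and $\ev_{\CV_0}(\sU)$
over $O_K/T^\epsilon$ is zero. Their tensor product over $O_K$ is an extension of two
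shifts of it, so it is zero as well. By Lemma~\ref{l:domain}, $\ev_{\CV_0}(\sU)=0$.
\qed[Theorem \ref{t:harm}]

\ssec{Proof of Proposition \ref{p:model}}

Call a model \emph{continuous} if, for almost all $y$, the lattice $\CE_y$ depends only
on the standard part of $y$, depends continuously on it, and is at a finite distance from
$L_y$. We construct one continuous model, and then move it towards $u$. Step 1 is a
version of Nevanlinna's lemma on the logarithmic derivative. Step 4 is in the spirit of
Langton's semistable reduction.

\sssec{Step 1}
Choose a non-zero rational vector field $\partial$ on $X$ and a cyclic vector $s$ of
$E^\vee$. For flat $v$, the functions $\varphi=\langle s,v\rangle$ are the solutions of
$$\partial^n\varphi+b_1\partial^{n-1}\varphi+\dots+b_n\varphi=0,\qquad
b_i\in{}^*\BC(X).$$
We claim that $\hbar^ib_i$ is finite at almost all $y$.

Let $Z'\supset Z$ be a finite set that contains the zeros and poles of $\partial$ and the
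standard parts of the poles of $s$. On the universal cover of $X-Z'$, write
$w_k=s\wedge\partial s\wedge\dots\wedge\partial^{k-1}s$ in a fixed flat frame. Let $C$ be
a compact subset of this cover that maps onto the complement of small discs around $Z'$.
Rescale $w_k$ so that $\max_C|w_k|=1$. The monodromy has size $e^{O(1/\hbar)}$, and the
maximum principle applies on the discs once the finitely many poles are cleared. Hence
$\hbar\log|w_k|$ is bounded above on every compact set.

Choose a generic standard basis $v_1,\dots,v_n$ in the flat frame. The Wronskian
$W_k=\langle w_k,v_1\wedge\dots\wedge v_k\rangle$ is then not infinitesimal at some point
of $C$. By the compactness theorem for subharmonic functions, $\hbar\log|W_k|$ is
bounded in $L^1_{\mathrm{loc}}$. On a disc with $\partial=d/dz$, it follows that $W_k$
has $O(1/\hbar)$ zeros $\zeta$, and that the harmonic function
$\log|W_k|-\sum_\zeta\log|z-\zeta|$ has all derivatives $O(1/\hbar)$.

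The function $1/|z|$ is locally integrable. So
$\sum_\zeta|z-\zeta|^{-1}=O(1/\hbar)$, for all $k$, on a subset of at least half the
area of the disc. On this subset $\partial^j\log W_k=O(\hbar^{-j})$. Our operator equals
$$(\partial-g_n)\cdots(\partial-g_1),\qquad g_k=\partial\log(W_k/W_{k-1}),$$
so $b_i=O(\hbar^{-i})$ there. A non-zero rational function over ${}^*\BC$ is a constant
times a function that is finite and not infinitesimal at almost all $y$. The claim
follows.

\sssec{Step 2}
Take the rational frame of $E$ in which a flat section has coordinates
$(\varphi,\hbar\partial\varphi,\dots,(\hbar\partial)^{n-1}\varphi)$. The connection
matrix is $A/\hbar$, where $A$ is finite at almost all $y$.

The bundle $E$ is obtained from the trivial bundle on this frame by finitely many
elementary modifications. Each is given by a point of a projective bundle, so it extends
over $\BO$. We obtain a vector bundle $\CE$ on $X_\BO$. It is $\nabla$-stable on the
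generic fiber and away from a divisor flat over $\BO$. Hence it is a model.

By Gronwall's inequality, for almost all $y$ the lattice $\CE_y$ depends only on the
standard part of $y$, and is locally Lipschitz in it. So the $\BM$-lattice spanned by
$\CE_y$ is invariant under monodromy, and hence under all matrices over $K$. After
rescaling, it equals the $\BM$-lattice spanned by $L_y$. Thus $\CE$ is continuous.

Steps 1 and 2 did not use the harmonicity of $u$. In particular, they apply to any
local system of rank one with monodromy in $\BM^\times$.

\sssec{Step 3}
Let $\CE$ be a continuous model. At almost all $y$ there is a basis $e_i$ of $L_y$ that
is orthogonal for $\CE$, with $\log\|e_i\|_\CE=\mu_i$ and $\mu_1\ge\dots\ge\mu_n$. We
claim that the $\mu_i$ are constant.

Let $v_j$ be a local basis as in (N1), and let $v_J$ be the induced basis of
$\wedge^k\sigma$. Then
\begin{equation}\label{e:mu}
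\mu_1+\dots+\mu_k=\max_{|J|=k}\big(\log\|v_J\|_\CE-\log\|v_J\|_u\big).
\end{equation}
The first term on the right is subharmonic, being locally uniformly close to an internal
subharmonic function. The second term is harmonic. By the maximum principle, applied to
the sections $z^Rv$, the function \eqref{e:mu} is bounded above near the exceptional
points. A subharmonic function on a punctured compact curve that is bounded above is
constant.

\sssec{Step 4}
Suppose that $\gamma=\mu_k-\mu_{k+1}>0$, and put $\epsilon_1=\min(\gamma,\epsilon)$. We
construct a $\nabla$-stable subbundle $\mathcal F\subset\CE/T^{\epsilon_1}$ whose fiber
at almost all $y$ is spanned by the $T^{\mu_i}e_i$, $i\le k$.

Rescale $\CE$ so that $\mu_1+\dots+\mu_k=0$. A flat section $c$ of $\wedge^kE$ then
satisfies $\|c\|_\CE\le\|c\|_u$. Call it \emph{extremal} at a point if equality holds
there. If $c'$ is extremal at $x$, then any $c$ can be written as
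\begin{equation}\label{e:ext}
c=\tau c'+c'',\qquad \tau\in{}^*\BC,\qquad
\|c''\|_\CE\le e^{-\gamma}\|c\|_u\ \text{ at }x.
\end{equation}
One of the $v_J$ is extremal at $x$. By the maximum principle in \eqref{e:mu}, it stays
extremal near $x$. Taking $c'=v_J$, we see that wherever
$\|c\|_\CE>e^{-\gamma}\|c\|_u$, the function $\log\|c\|_\CE$ is locally
$\log\|v_J\|_u$ plus a constant. By (N1), the function
\begin{equation}\label{e:Lip}
\max\big(\log\|c\|_\CE,\ \log\|c\|_u-\gamma\big)
\end{equation}
is therefore Lipschitz, with a constant that is independent of $c$.

Fix $\eta<\epsilon_1$. Take a good cover of $X$ by discs $D_\alpha$ of small diameter
$\delta$, with no point of $Z$ in an overlap. On each disc choose a flat section that is
extremal at one point. If the disc contains a point of $Z$, multiply the section by
$z^R$. Call the result $c_\alpha$. By \eqref{e:ext}, \eqref{e:Lip} and (N2), we have
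$\|c_\alpha\|_\CE\ge e^{-O(\delta)}\|c_\alpha\|_u$. For small $\delta$ there are also
constants $\tau_{\alpha\beta}\in\BM^\times$ with
$$\|c_\alpha-\tau_{\alpha\beta}c_\beta\|_\CE\le e^{-\eta}\|c_\alpha\|_\CE$$
at almost all points of the overlaps.

The $\tau_{\alpha\beta}$ form a cocycle modulo $1+T^\eta\BO$. Since $H_1(X,\mathbb Z)$
is free, we may adjust them to form a cocycle in $\BM^\times$. Twist by the
corresponding local system of rank one, and let $\mathcal L$ be its model from Step 2.
The $c_\alpha$ now agree on overlaps up to a relative error $e^{-\eta}$. So
$\log\|c_\alpha\|$, computed in $\wedge^k\CE\otimes\mathcal L$, is a globally defined
function. As in Step 3, it is subharmonic and bounded above, hence constant. Rescale it
to zero.

By the maximum principle, the $c_\alpha$ define a global section of
$(\wedge^k\CE\otimes\mathcal L)^\flat/T^\eta$. By Lemma~\ref{l:GAGA}, this section is
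algebraic. It is horizontal, since $Rc_\alpha\equiv0$ modulo $T^\eta$. On the special
fiber of $X_\BO$ it is a non-zero horizontal section for a connection with nilpotent
residues, so it has no zeros. At almost all $y$ it spans the line of
$e_1\wedge\dots\wedge e_k$ modulo $T^\eta$. Hence it satisfies the Pl\"ucker relations,
and it defines a subbundle $\mathcal F_\eta\subset\CE/T^\eta$ with the required
properties.

The $\mathcal F_\eta$ are determined by their fibers, so they are compatible points of a
Quot scheme. By saturation, $\BO/T^{\epsilon_1}=\varprojlim_{\eta<\epsilon_1}\BO/T^\eta$.
So they come from a subbundle $\mathcal F\subset\CE/T^{\epsilon_1}$.

\sssec{Step 5}
Put
$$\CE'=T^{-\epsilon_1}\cdot\ker\big(\CE\to(\CE/T^{\epsilon_1})/\mathcal F\big).$$
This is again a model. If we rescale so that $\mu_{k+1}=0$, then
$\CE'_y=(\CE_y+L_y)\cap T^{-\epsilon_1}\CE_y$ for almost all $y$. So $\CE'$ is
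continuous. In passing from $\CE$ to $\CE'$, the gap $\mu_k-\mu_{k+1}$ decreases by
$\min(\gamma,\epsilon)$, and the other gaps do not change.

After finitely many such modifications all the $\mu_i$ are equal. A last rescaling makes
them zero.
\qed[Proposition \ref{p:model}]

\begin{thebibliography}{AGKRRV}

\bibitem[AGKRRV]{AGKRRV} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum
and Y.~Varshavsky, \emph{The stack of local systems with restricted variation and
geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[BBMY]{BBMY} R.~Bezrukavnikov, P.~Boixeda Alvarez, M.~McBreen and Z.~Yun,
\emph{Affine Springer fiber and the small quantum group}, arXiv:2604.11966.

\bibitem[BD]{BD} A.~Beilinson and V.~Drinfeld, \emph{Opers}, arXiv:math/0501398.

\bibitem[Ber]{Ber} D.~Beraldo, \emph{Tempered D-modules and Borel--Moore homology
vanishing}, arXiv:1904.10903.

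\bibitem[BHOS]{BHOS} J.~Beimler, M.~Hu, W.~Olsen and V.~Shende, \emph{Mirror symmetry
for the Painlev\'e character varieties}, arXiv:2606.04965.

\bibitem[BZN]{BZN} D.~Ben-Zvi and D.~Nadler, \emph{Betti geometric Langlands},
Proc. Sympos. Pure Math. 97.2 (2018).

\bibitem[Cop]{Cop} W.~A.~Coppel, \emph{Dichotomies in stability theory}, Lecture Notes
in Math. 629 (1978).

\bibitem[DP]{DP} R.~Donagi and T.~Pantev, \emph{Langlands duality for Hitchin systems},
Invent. Math. 189 (2012).

\bibitem[GLC1]{GLC1} D.~Gaitsgory and S.~Raskin, \emph{Proof of the geometric Langlands
conjecture I: construction of the functor}, arXiv:2405.03599.

\bibitem[GLC4]{GLC4} D.~Arinkin, D.~Beraldo, L.~Chen, J.~F\ae rgeman, D.~Gaitsgory,
K.~Lin, S.~Raskin and N.~Rozenblyum, \emph{Proof of the geometric Langlands conjecture
IV: ambidexterity}, arXiv:2409.08670.

\bibitem[GLC5]{GLC5} D.~Gaitsgory and S.~Raskin, \emph{Proof of the geometric Langlands
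conjecture V: the multiplicity one theorem}, arXiv:2409.09856.

\bibitem[GS]{GS} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and
$p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).

\bibitem[GV]{GV} S.~Guillermou and C.~Viterbo, \emph{The singular support of sheaves is
$\gamma$-coisotropic}, Geom. Funct. Anal. 34 (2024).

\bibitem[JY]{JY} X.~Jin and Z.~Yun, \emph{Mirror symmetry of the affine Toda systems},
arXiv:2605.21159.

\bibitem[KNPS]{KNPS} L.~Katzarkov, A.~Noll, P.~Pandit and C.~Simpson, \emph{Harmonic maps
to buildings and singular perturbation theory}, arXiv:1311.7101.

\bibitem[KPS]{KPS} T.~Kuwagaki, A.~Petr and V.~Shende, \emph{On Fukaya categories and
prequantization bundles}, arXiv:2406.08852.

\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren
Math. Wiss. 292 (1990).

\bibitem[Ku1]{Ku1} T.~Kuwagaki, \emph{$\hbar$-Riemann--Hilbert correspondence},
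arXiv:2202.04400.

\bibitem[Ku2]{Ku2} T.~Kuwagaki, \emph{Almost equivalences between Tamarkin category and
Novikov sheaves}, arXiv:2406.08245.

\bibitem[KW]{KW} A.~Kapustin and E.~Witten, \emph{Electric-magnetic duality and the
geometric Langlands program}, Commun. Number Theory Phys. 1 (2007).

\bibitem[Nee]{Nee} A.~Neeman, \emph{The chromatic tower for $D(R)$}, Topology 31 (1992).

\bibitem[NY]{NY} D.~Nadler and Z.~Yun, \emph{Spectral action in Betti geometric
Langlands}, Israel J. Math. 232 (2019).

\bibitem[Sch1]{Sch1} P.~Scholze, \emph{Wild Betti sheaves}, arXiv:2505.24599.

\bibitem[Sch2]{Sch2} P.~Scholze, \emph{Geometric Langlands (after Gaitsgory, Raskin,
\dots)}, S\'eminaire Bourbaki, no.~1252 (2026).

\bibitem[She]{She} V.~Shende, \emph{Microsheaves from Hitchin fibers via Floer theory},
arXiv:2108.13571.

\bibitem[Tam]{Tam} D.~Tamarkin, \emph{Microlocal condition for non-displaceability},
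arXiv:0809.1584.

\bibitem[Zh]{Zh} B.~Zhang, \emph{Non-linear microlocal cut-off functors},
arXiv:2406.02725.

\end{thebibliography}

\end{document}
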